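\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Xv}{X^{\mathrm v}}
\newcommand{\Xc}{X^{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

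\title{Chaos in temperature for random $K$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove chaos in temperature for the random $K$-SAT model, for every $K\ge3$ and every clause density. Outside an event of exponentially small probability, (i) the overlap of two Gibbs samples at distinct positive temperatures is close to a constant, which is determined by the local structure of the formula; and (ii) a uniformly random optimal assignment is correlated with a positive-temperature sample only through that local structure.
\end{abstract}

\maketitle

\section{Introduction}

In a glassy phase, the Gibbs measure of a disordered system is carried by a few regions of configuration space. These regions are the winners of a close competition between energy and entropy. Temperature sets the rate of exchange between the two quantities, and so one expects any change of temperature, however small, to produce an entirely new set of winners. This phenomenon is known as ``chaos in temperature''.

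The usual way to detect chaos is to draw one sample at each of two temperatures, keeping the disorder fixed, and to measure their overlap. In a random satisfiability problem this overlap need not be small. A variable whose nearby clauses mostly ask for it to be true will tend to be true at both temperatures. The question is whether the samples have anything \emph{else} in common. At equal temperatures they can: with positive probability they fall in the same dominant region, and then they agree more than their neighborhoods can explain.

Here we show that at distinct temperatures they have nothing else in common. The overlap converges to the value predicted by the local structure, and every other value has exponentially small probability. No restriction is placed on the clause density or on the type of replica symmetry breaking, and the Hamiltonian is not perturbed.

Sections~\ref{model}--\ref{results} contain the model, notation, background and results. Some remaining questions are listed in Section~\ref{open}.

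\subsection{Model}\label{model}
Fix an integer $K\ge3$ and a number $\alpha>0$. The random formula $\Phi$ on the variables $1,\dots,N$ has a Poisson number of clauses, with mean $\alpha N$. Each clause $a$ consists of independent uniform indices $i(a,1),\dots,i(a,K)$ and independent uniform signs $J_{a,1},\dots,J_{a,K}$. An assignment $\sigma\in\{\pm1\}^N$ \emph{violates} $a$ if $J_{a,j}\sigma_{i(a,j)}=1$ for every $j$. Let $H(\sigma)$ be the number of violated clauses. For $\beta\in(0,\infty)$, the Gibbs measure is
\[
G_\beta(\sigma)=\frac{e^{-\beta H(\sigma)}}{Z_\beta},\qquad\text{where}\quad Z_\beta=\sum_\sigma e^{-\beta H(\sigma)}.
\]
We let $G_\infty$ be the uniform measure on the minimizers of $H$. If $\Phi$ is satisfiable, this is the uniform measure on satisfying assignments.

Two variables are adjacent if they share a clause. For $R\ge1$, the \emph{neighborhood} $T_R(i)$ consists of all clauses containing a variable at distance less than $R$ from $i$, together with their variables and signs. It is rooted at $i$, and the variables at distance less than $R$ are called \emph{inner}. As $N\to\infty$, $T_R(i)$ converges in law to the first $R$ generations $T_R$ of a Galton--Watson tree $T$. In this tree each variable has a Poisson$(\alpha K)$ number of child clauses, each clause has $K-1$ child variables, and the signs are independent and uniform. We identify isomorphic trees, ignoring the order of clauses and of positions within a clause. For a possible value $t$ of $T_R$, set
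\[
p(t)=\P(T_R=t),\qquad V_t=\{i: T_R(i)=t\}.
\]

\subsection{Notation}\label{notation}
Throughout, $0<\beta<\beta'\le\infty$. Given $\Phi$, we draw $\tau$ from $G_\beta$ and $\sigma$ from $G_{\beta'}$, independently. Their \emph{overlap} is
\[
\cR(\sigma,\tau)=\frac1N\sum_{i=1}^N\sigma_i\tau_i.
\]
The symbols $\P$ and $\E$ refer to all the randomness present, including these samples. An event holds \emph{with overwhelming probability} (w.o.p.) if, for some $c>0$, it fails with probability at most $e^{-cN}$ for all large $N$. This $c$ may depend on every parameter other than $N$. The letter $C$ and the notation $O(\cdot)$ stand for constants that may depend on $K,\alpha,\beta$, and on the parameter $\eta$ of Section~\ref{interp_section}. Any other dependence is displayed. Finally, we abbreviate
\[
b=1-e^{-\beta},\qquad \lambda=1-2^{1-K}b\in(0,1).
\]

\subsection{Motivation}\label{motivation}
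Chaos in temperature was predicted for short-range spin glasses by Fisher and Huse \cite{FH} and Bray and Moore \cite{BM}. On sparse random graphs, the prediction is supported by cavity computations. Zdeborov\'a and Krzakala \cite{ZK} followed individual Gibbs states as the temperature varies, and found chaos in XORSAT and graph coloring. Parisi and Rizzo \cite{PR} studied diluted spin glasses and concluded that the effect is much stronger when the system is locally heterogeneous. Our proof makes direct use of such heterogeneity.

Among mean-field models, the rigorous results concern fully connected Gaussian Hamiltonians. Chen and Panchenko \cite{CP13} and Chen \cite{Chen} obtained the first of these for mixed $p$-spin models, and Panchenko \cite{P16} proved chaos for generic even mixtures. Certain spherical mixtures are treated in \cite{CP17,BSZ}. Chaos is not automatic: Subag \cite{Subag} showed that it fails in pure spherical models at low temperature. For diluted models, including $K$-SAT, the closest result is that of Chen and Panchenko \cite{CP18}. It concerns chaos in \emph{disorder} at zero temperature, and it is proved at large connectivity by comparison with a Gaussian model. We know of no earlier proof of chaos in temperature for $K$-SAT at parameters where replica symmetry is broken.

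Such parameters exist. Coja-Oghlan, M\"uller and Ravelomanana \cite{CMR} proved that for large $K$, low temperature, and suitable $\alpha$ near the satisfiability threshold, the average correlation between two variables does not tend to zero. If $\cR_{j,k}$ denotes the overlap of the $j$th and $k$th of several samples from the \emph{same} measure $G_\beta$, then
\[
\frac1{N^2}\sum_{i,j}\E\big[\Cov_{G_\beta}(\tau_i,\tau_j)^2\big]=\E\big[\cR_{1,2}^2-2\cR_{1,2}\cR_{1,3}+\cR_{1,2}\cR_{3,4}\big].
\]
So at those parameters, the overlap at equal temperatures does not concentrate.

\subsection{Results}\label{results}
The main theorem says that any difference in temperature forces concentration.

\begin{thm}\label{main}
Let $K\ge3$, $\alpha>0$ and $0<\beta<\beta'<\infty$. There is a constant $u=u(K,\alpha,\beta,\beta')$ with the following property. For every $\eps>0$ there is $c>0$ such that for all large $N$,
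\[
\P\big(|\cR(\sigma,\tau)-u|>\eps\big)\le e^{-cN}.
\]
\end{thm}

The value of $u$ is given in \eqref{u_def}. By Markov's inequality, for all but an exponentially unlikely set of pairs $(\Phi,\sigma)$, the assignments whose overlap with $\sigma$ differs from $u$ by more than $\eps$ carry an exponentially small share of $Z_\beta$. In other words, staying unusually close to a colder sample has an extensive cost in free energy.

We deduce Theorem~\ref{main} from a statement that also covers $\beta'=\infty$. It involves the \emph{local magnetization}
\begin{equation}\label{m_def}
m_\beta(t)=\lim_{N\to\infty}\frac{1}{p(t)N}\,\E\sum_{i\in V_t}\tau_i,
\end{equation}
whose existence is part of Theorem~\ref{local}. We put $m_\beta(T_R(i))=0$ if $T_R(i)$ is not a tree.

\begin{thm}\label{decorr}
Let $K\ge3$, $\alpha>0$ and $0<\beta<\beta'\le\infty$. For every $\eps>0$ and every sufficiently large $R$, w.o.p.
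\[
\bigg|\frac1N\sum_{i=1}^N\sigma_i\big(\tau_i-m_\beta(T_R(i))\big)\bigg|\le\eps.
\]
\end{thm}

Thus, once its local bias is subtracted, the hotter sample is orthogonal to the colder one. In particular, it is orthogonal to a uniformly random satisfying assignment whenever one exists. Both theorems need the following auxiliary result about a single temperature.

\begin{thm}\label{local}
Let $K\ge3$, $\alpha>0$ and $\beta\in(0,\infty)$. For every $R\ge1$ and every possible value $t$ of $T_R$, the limit \eqref{m_def} exists, and for every $\eps>0$, w.o.p.
\[
\bigg|\frac1N\sum_{i\in V_t}\tau_i-p(t)m_\beta(t)\bigg|\le\eps.
\]
Moreover, $(m_\beta(T_R))_{R\ge1}$ is a martingale.
\end{thm}

Let $m_\beta(T)$ be the limit of this bounded martingale. We will use the constants
\begin{equation}\label{u_def}
u=\E\big[m_\beta(T)\,m_{\beta'}(T)\big],\qquad q_*=\E\big[m_\beta(T)^2\big].
\end{equation}

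\begin{remark}
All the bounds are exponential. They therefore survive conditioning on there being exactly $\lfloor\alpha N\rfloor$ clauses and on no clause repeating a variable, since this event has probability of order $N^{-1/2}$.
\end{remark}

Apart from standard facts, the proofs use one outside result. This is the M\'ezard--Parisi formula for the free energy of $K$-SAT, recently proved by Panchenko \cite{P26} and stated below as Theorem~\ref{MP}. (A different proof for even arity is in \cite{OAI}.) Section~\ref{sketch} outlines the argument, and Section~\ref{prelim} collects the general tools. Theorems~\ref{local}, \ref{decorr} and~\ref{main} are then proved in Sections~\ref{local_proof}, \ref{decorr_proof} and~\ref{main_proof}.

\subsection{Open problems}\label{open}
\begin{enumerate}
\item Determine how the rate $c$ depends on $\beta'-\beta$ and $\eps$. Our argument uses very rare subformulas and gives a very small rate.
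\item Prove the analogue of Theorem~\ref{local} at $\beta=\infty$. Combined with Theorem~\ref{decorr}, this would extend Theorem~\ref{main} to $\beta'=\infty$, which we do not claim.
\item Treat formulas in which all variables have the same degree. The subformulas we use do not occur there.
\end{enumerate}

\section{Proof sketches}\label{sketch}
This section is informal, and nothing later depends on it.

\subsection{Proof sketch of Theorem~\ref{local}}
Apply a small field $\mu$ to the variables in $V_t$. We would like an upper bound on the resulting free energy that is exact at $\mu=0$ and smooth in $\mu$. Such a bound determines the response to the field, as in the proof that the Parisi formula is differentiable \cite{T06,P08}.

The interpolation method of \cite{FL,PT} does not apply directly, because $V_t$ depends on the clauses being interpolated. So we set aside a small fraction $A$ of the variables, apply the field only to neighborhoods lying inside $A$, and interpolate only the clauses that avoid $A$. What remains at the end is a forest. If the order parameter solves the cavity equation exactly, the free energy of this forest is again the M\'ezard--Parisi functional, and so nothing has been lost. Since $A$ can be chosen at random, it is a representative sample.

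\subsection{Proof sketch of Theorem~\ref{decorr}}
The formula contains a positive density of small pendant trees that we call \emph{probes}. Each probe acts on one variable of the rest of the formula as a field with a uniformly random sign. The strength is $h$ at inverse temperature $\beta$ and $h'$ at $\beta'$. By choosing the shape of the tree we can make $h$ and $h'/h$ as small as we like. The $n$ probe signs are then a weak noise that $\tau$ feels and $\sigma$ hardly does. The information about them in $\sigma$ is of order $h'^2n$.

It therefore suffices to show that no vector chosen without knowledge of the signs can predict the nonlocal part of $\tau$, except with probability $e^{-c_0h^2n}$, where $c_0$ does not depend on the probe. Suppose $w$ were a good predictor. Biasing the signs in the direction of $w$ would then raise $\log Z_\beta$ at a small cost in entropy. This gives a lower bound on the fractional moment of $Z_\beta$ of order $x$, taken over the signs. On the other hand, the interpolation gives
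\[
\frac1x\log\E_{\rm signs}Z_\beta^x\ \le\ \log Z_\beta+\tfrac12\,xh^2n\,q(x)+\text{smaller terms}.
\]
Here $q(x)$ is the overlap at level $x$ of an almost optimal order parameter. The local magnetization alone accounts for $q_*$ in this bound. So there is no room for any further prediction, provided that $q(x)\to q_*$ as $x\to0$. The use of small fluctuations to obtain chaos is in the spirit of \cite{Chatterjee}.

The convergence $q(x)\to q_*$ is the main step. It says that the lowest levels of the order parameter are asymptotically functions of the tree $T$, a form of endogeny in the sense of \cite{AB}. It plays the role of the theorem of Auffinger and Chen \cite{AC} that the Parisi measure has $0$ in its support when there is no external field. To prove it, we move all the randomness below level $x$ that is not explained by the tree up to level $x$. To first order, the functional changes by a difference of two variances. A Hoeffding decomposition shows that this difference is strictly negative unless there was no such randomness to move.

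\subsection{Proof sketch of Theorem~\ref{main}}
Theorem~\ref{decorr} lets us replace $\tau_i$ by $m_\beta(T_R(i))$ in the overlap. Theorem~\ref{local} then lets us replace $\sigma_i$ by $m_{\beta'}(T_R(i))$.

\section{General preliminaries}\label{prelim}
Only the inverse temperature $\beta<\infty$ appears in this section.

\subsection{Concentration}
\begin{lemma}\label{conc}
Suppose $X$ is a function of the collection of clauses that changes by a bounded amount, uniformly in $N$, when one clause is added. Then for every $\eps>0$, w.o.p. $|X-\E X|\le\eps N$.
\end{lemma}

\begin{proof}
Given the number of clauses, apply the bounded differences inequality. The conditional mean is a Lipschitz function of that number, which is Poisson.
\end{proof}

This applies to $\log Z_\beta$. It also applies to $|V_t|$, for the following reason. If $j$ is an inner variable of $T_R(i)$ and $i\in V_t$, then $j$ is joined to $i$ by a path of length less than $R$ through variables whose degrees are bounded in terms of $t$. Hence
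\begin{equation}\label{bounded_dep}
\text{each variable is inner in $T_R(i)$ for at most $C(t)$ elements $i\in V_t$.}
\end{equation}
Adding a clause therefore changes at most $2KC(t)$ elements of $V_t$. In particular, $|V_t|/N$ is w.o.p.\ within any fixed distance of $p(t)$.

\subsection{The M\'ezard--Parisi formula}
Let $\cM_0=\{\pm1\}$, and let $\cM_{j+1}$ be the space of probability measures on $\cM_j$ with the weak topology. Each of these spaces is compact and metrizable. Fix \emph{levels} $0=x_0<x_1<\dots<x_r=1$. A \emph{survey} is an element $\xi\in\cM_r$. Its \emph{chain} starts at $\xi_0=\xi$, and $\xi_l\in\cM_{r-l}$ is drawn from the measure $\xi_{l-1}$. The final state $s=\xi_r$ is the \emph{spin} of the chain. For a sign $J$, we write $J\xi$ for the survey obtained by multiplying the spin by $J$.

Let $X$ be a function of the spins of finitely many independent chains, which we call its \emph{inputs}. Write $\E_l$ for expectation given their states up to level $l$. Define
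\begin{equation}\label{recursion}
X_r=X,\qquad X_{l-1}=\frac1{x_l}\log\E_{l-1}e^{x_lX_l},\qquad \Lambda X=X_0.
\end{equation}
By induction, $X_l$ is a continuous function of the level-$l$ states. The map $\Lambda$ is monotone and convex, it commutes with the addition of constants, and it is additive over functions with disjoint sets of inputs.

We recall the standard representation of $\Lambda$ by Ruelle probability cascades \cite[Section 2.3]{P13}. Let $(\mathsf v_\gamma)_{\gamma\in\mathbb N^{r-1}}$ be the cascade weights with parameters $x_1,\dots,x_{r-1}$. Independently, let each chain branch along the tree with leaves $\gamma$, so that each leaf carries a copy $X^\gamma_{r-1}$ of $X_{r-1}$. Then, with the surveys held fixed,
\begin{equation}\label{rpc}
\Lambda X=\E\log\sum_\gamma\mathsf v_\gamma\exp X_{r-1}^\gamma .
\end{equation}

The weight of a clause with signs $J_1,\dots,J_K$ is
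\[
\psi(s_1,\dots,s_K)=1-b\prod_{j=1}^K\frac{1+J_js_j}{2}.
\]
Let $d$ be Poisson$(\alpha K)$, let $\psi,\psi_1,\psi_2,\dots$ have independent uniform signs, and set
\[
\Xv=\log\sum_{s=\pm1}\prod_{a=1}^d\psi_a(s,s_{a,2},\dots,s_{a,K}),\qquad \Xc=\log\psi(s_1,\dots,s_K).
\]
Note that $|\Xv|\le1+\beta d$ and $|\Xc|\le\beta$. For a probability measure $\pi$ on $\cM_r$, give the inputs independent surveys of law $\pi$. The M\'ezard--Parisi functional \cite{MP} is
\[
\cP(\mathbf x,\pi)=\E\Lambda\Xv-\alpha(K-1)\,\E\Lambda\Xc,\qquad \mathbf x=(x_1,\dots,x_r).
\]

\begin{thm}[{\cite[Theorem 2.1]{P26}}]\label{MP}
For $K\ge2$, $\alpha>0$ and $\beta\in(0,\infty)$, the limit $F=\lim_{N\to\infty}N^{-1}\E\log Z_\beta$ exists. It equals the infimum of $\cP(\mathbf x,\pi)$ over all $r$, all levels $\mathbf x$, and all point masses $\pi$.
\end{thm}

In \cite{P26} the functional is written in the form \eqref{rpc}, and the survey is encoded by a function of uniform random variables. Lemma~\ref{interp} with $A=\varnothing$ shows that
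\begin{equation}\label{upper_all}
F\le\cP(\mathbf x,\pi)\quad\text{for every $\mathbf x$ and every $\pi$.}
\end{equation}

We will need a series for $\Lambda\Xc$. Sample $n$ leaves independently from the weights $(\mathsf v_\gamma)$, and let $\theta$ be their genealogy. Let $\phi_\theta(\xi)$ be the probability that $n$ spins, drawn independently at such leaves from the branching chain of $\xi$, all equal $+1$. Expanding the logarithm in \eqref{rpc} gives
\begin{equation}\label{series}
\Lambda\Xc=-\sum_\theta\nu_\theta\prod_{j=1}^K\phi_\theta(J_j\xi^j),\qquad \nu_\theta=\frac{b^n}{n}\,\P(\theta)>0,
\end{equation}
where the sum runs over genealogies of all sizes $n\ge1$.

\subsection{Two properties of the recursion}
The first property is the cavity recursion of \cite{MP}.

\begin{lemma}\label{cavity}
Fix $d$ and the signs in $X=\Xv$. For each $l<r$ there is a measurable function $\hat\xi_l\in\cM_{r-l}$ of the level-$l$ states of the inputs such that the following hold.
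\begin{itemize}
\item[(a)] Let $Y$ be a function of $s$ and of further independent inputs. Then
\[
\Big(\log\sum_se^{Y(s)}\prod_{a\le d}\psi_a(s,\cdot)\Big)_l=X_l+Y_l,
\]
where on the right, $s$ is the spin of a chain in state $\hat\xi_l$.
\item[(b)] Reweight the input chains by $D_l=\prod_{j=1}^le^{x_j(X_j-X_{j-1})}$. Then $\hat\xi_l$ is distributed as the level-$l$ state of the chain started at $\hat\xi_0$. Moreover, $\E_0D_l=1$ and $|\log D_l|\le2x_l(1+\beta d)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat\xi_{r-1}(s)$ be proportional to $\E_{r-1}\prod_a\psi_a(s,\cdot)$. For $l\le r-1$, let $\hat\xi_{l-1}$ be the conditional law of $\hat\xi_l$ given level $l-1$, reweighted by $e^{x_l(X_l-X_{l-1})}$. Part (a) holds for $l=r-1$ because $x_r=1$. It follows for smaller $l$ from \eqref{recursion} by downward induction. Part (b) holds by construction, and the bound comes from
\[
\log D_l=x_lX_l-\sum_{j<l}(x_{j+1}-x_j)X_j.\qedhere
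\]
\end{proof}

We call $\hat\xi=\hat\xi_0$ the \emph{cavity output}. The second property is an expansion whose error does not depend on the number of levels.

\begin{lemma}\label{expansion}
Consider any filtration $(\mathcal F_l)_{l=0}^L$ and any parameters $x_1,\dots,x_L\in(0,x]$. Let $X_L=X$ be $\mathcal F_L$-measurable with $|X|\le M$, and define $X_l$ by the recursion in \eqref{recursion}. Then $0\le X_l-\E_lX\le xM^2/2$, and
\[
\bigg|X_0-\E_0X-\frac12\sum_{l=1}^Lx_l\,\E_0(\E_lX-\E_{l-1}X)^2\bigg|\le Cx^2M^3
\]
for an absolute constant $C$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $\E_lX\le X_l\le x^{-1}\log\E_le^{xX}$, and Hoeffding's lemma then gives the first claim. The second claim follows from the first if $xM>1$, so assume $xM\le1$.

Tilting by $e^{yX_l}$ with $0\le y\le x$ changes a variance by a factor of at most $e^{2xM}$. Since $|X_l|\le M$, Taylor's formula gives
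\[
X_{l-1}-\E_{l-1}X_l=\tfrac12x_l\Var_{l-1}(X_l)\,(1+O(xM)).
\]
It remains to replace $X_l$ by $\E_lX$ in these variances. The difference $U_l=X_l-\E_lX$ is a supermartingale with values in $[0,\bar U]$, where $\bar U=xM^2/2$, and $U_L=0$. Hence
\[
\sum_l\E_0\Var_{l-1}(U_l)\le\sum_l\E_0\big[U_l^2-U_{l-1}^2+2\bar U(U_{l-1}-U_l)\big]\le2\bar U^2 .
\]
We also have $\sum_l\E_0\Var_{l-1}(\E_lX)\le M^2$. By Cauchy--Schwarz, the replacement changes the weighted sum of variances by at most $x(2\sqrt2M\bar U+2\bar U^2)=O(x^2M^3)$.
\end{proof}

\subsection{Exact minimizers}\label{min_section}
Take the levels $x_l=l/r$ with $r\ge2$, and write $\cP_r(\pi)$ for the functional. It is continuous on a compact space, so it has a minimizer $\pi_r$. Because the signs are uniform, we can take $\pi_r$ to be invariant under $\xi\mapsto-\xi$. We have
\begin{equation}\label{eps_r}
\eps_r:=\cP_r(\pi_r)-F\to0\quad\text{as }r\to\infty.
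\end{equation}
Indeed, given any $(\mathbf x,\pi)$, we can round its levels to multiples of $1/r$ and let the chain move deterministically at the unused levels. Since $\cP$ is continuous in $\mathbf x$, \eqref{eps_r} follows from Theorem~\ref{MP} and \eqref{upper_all}.

\begin{lemma}\label{fixed}
If $d$ and the signs are random as in $\Xv$, and the input surveys have law $\pi_r$, then the cavity output has law $\pi_r$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_r$, and let $\hat\pi$ be the law of the output, which is also symmetric. Put $Q_\theta=\int\phi_\theta\,d\pi$ and $\hat Q_\theta=\int\phi_\theta\,d\hat\pi$. We differentiate $\cP_r((1-z)\pi+z\hat\pi)$ at $z=0$.

The function $\Xv$ has $d(K-1)$ inputs, and size-biasing $d$ adds one clause. By Lemma~\ref{cavity}(a), adding a clause increases $\Lambda\Xv$ by $\Lambda\Xc$, evaluated with first input $\hat\xi$. So by \eqref{series}, the derivative of $\E\Lambda\Xv$ is
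\[
-\alpha K(K-1)\sum_\theta\nu_\theta\,\hat Q_\theta(\hat Q_\theta-Q_\theta)Q_\theta^{K-2}.
\]
The derivative of $\E\Lambda\Xc$ is $-K\sum_\theta\nu_\theta(\hat Q_\theta-Q_\theta)Q_\theta^{K-1}$. Minimality of $\pi$ now gives
\[
0\le-\alpha K(K-1)\sum_\theta\nu_\theta(\hat Q_\theta-Q_\theta)^2Q_\theta^{K-2}.
\]
By symmetry and Jensen's inequality, $Q_\theta\ge2^{-n}>0$. Hence $\hat Q_\theta=Q_\theta$ for every $\theta$.

It remains to see that these integrals determine a measure. On $\cM_1$, the functions $\phi_\theta$ are the powers of $\xi(+1)$. On $\cM_{j+1}$, they are the finite products of integrals $\int\phi_{\theta'}\,d\xi$ of the corresponding functions on $\cM_j$. By induction and the Stone--Weierstrass theorem, they span a dense subalgebra of $C(\cM_r)$ together with the constants. Thus $\hat\pi=\pi$.
\end{proof}

By Lemma~\ref{fixed} and Kolmogorov's extension theorem, we can attach a survey to every variable of $T$ with two properties. First, each survey is the cavity output of the surveys one generation below. Second, for each $R$, the decorated subtrees rooted in generation $R$ are independent copies of the whole decorated tree, independent of $T_R$. The root survey $\xi$ has law $\pi_r$. We run its chain, conditionally independently of everything else, and call the spin $s$. Define
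\begin{equation}\label{mq_def}
m_r(t)=\E[s\mid T_R=t],\qquad q_r(l/r)=\E\big[\E[s\mid\xi_l]^2\big].
\end{equation}
Then $m_r(T_R)$ is a martingale in $R$, and $q_r$ is nondecreasing.

\subsection{Interpolating part of the formula}\label{interp_section}
Split the variables into sets $A$ and $B$. Let $\Phi_A$ consist of the clauses that contain a variable of $A$, and let $\Phi_B$ consist of the others. These two subformulas are independent, and the mean number of clauses in $\Phi_B$ is $\alpha_B=\alpha N(|B|/N)^K$.

An \emph{external clause} has uniform signs, one uniformly chosen variable of $B$, and $K-1$ new inputs whose surveys have law $\pi$. Let $\Phi_{\rm ext}$ consist of a Poisson$(K\alpha_B)$ number of independent external clauses. The next lemma is the bound of Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}, with an extra term carried along.

\begin{lemma}\label{interp}
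Let $\omega$ be a finite vector of independent uniform signs, and let $U(\tau,\omega)$ be any deterministic function. Fix $(\mathbf x,\pi)$ and a level $x=x_L$ with $0<L<r$. Then
\begin{multline*}
\E\,\frac1x\log\E_\omega\Big(\sum_\tau e^{U(\tau,\omega)}\prod_{a\in\Phi_B}\psi_a\Big)^x\\
\le\E\Lambda\Big(\log\sum_\tau e^{U(\tau,\omega)}\prod_{a\in\Phi_{\rm ext}}\psi_a\Big)-(K-1)\alpha_B\,\E\Lambda\Xc,
\end{multline*}
where on the right, $\omega$ is an additional input that is sampled at level $L$. If $U$ does not depend on $\omega$, the left side is the expected logarithm of the sum.
\end{lemma}

\begin{proof}
For $z\in[0,1]$, take three independent Poisson families of clauses:
\begin{itemize}
\item ordinary clauses on $B$, with mean number $z\alpha_B$;
\item external clauses, with mean number $(1-z)K\alpha_B$;
\item clauses having $K$ new inputs and no variables, with mean number $z(K-1)\alpha_B$.
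\end{itemize}
Let $\varphi(z)$ be the expectation of $\Lambda$ applied to the log partition function with these clauses and the weight $e^U$. By additivity of $\Lambda$, the claim is $\varphi(1)\le\varphi(0)$.

By \eqref{rpc}, $\varphi(z)$ is the expected log partition function of a Gibbs measure on pairs $(\tau,\gamma)$. Denote the corresponding average by $\langle\cdot\rangle$. For $n$ replicas $(\tau^k,\gamma^k)$ with genealogy $\theta$, put
\[
y=\frac1{|B|}\sum_{i\in B}\E_J\prod_{k=1}^n\frac{1+J\tau_i^k}2,\qquad y'=\E_J\int\phi_\theta(J\xi)\,\pi(d\xi).
\]
Differentiating the Poisson probabilities and expanding the logarithms, we find
\[
\varphi'(z)=-\alpha_B\sum_{n\ge1}\frac{b^n}n\,\E\big\langle y^K-Kyy'^{K-1}+(K-1)y'^K\big\rangle .
\]
Since $y,y'\ge0$, convexity of $y\mapsto y^K$ shows that $\varphi'(z)\le0$.
\end{proof}

We will apply the lemma conditionally on $\Phi_A$, with $\pi=\pi_r$ and with $U$ containing the energy of $\Phi_A$. To evaluate the right side, take $|A|=\lfloor\eta N\rfloor$. By a \emph{component} $\Gamma$ we mean a connected component of $\Phi_A$, possibly a single variable, together with the external clauses attached to it. Let $X^\Gamma$ be its log partition function, which is a function of the external inputs.

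If $\Gamma$ is a tree and $i$ is one of its variables, root $\Gamma$ at $i$ and apply the cavity recursion from the leaves inward. This produces a survey $\xi^i$. By repeated use of Lemma~\ref{cavity}(a),
\begin{equation}\label{one_site}
\begin{gathered}
\text{inserting a weight $e^{Y(\tau_i)}$ in $\Gamma$ increases $\Lambda X^\Gamma$ by $\Lambda Y$,}\\
\text{where the spin in $Y$ has survey $\xi^i$.}
\end{gathered}
\end{equation}
Let $V_t^A$ be the set of $i\in V_t$ whose inner variables all lie in $A$. This set is determined by $\Phi_A$. Let $|t|$ be the number of inner variables of $t$.

\begin{lemma}\label{forest}
There is $\eta_0=\eta_0(K,\alpha)\in(0,1/2)$ such that the following hold for $\eta\in(0,\eta_0]$ and fixed $r$, as $N\to\infty$.
\begin{itemize}
\item[(a)] The component of a uniformly chosen variable is a tree with probability tending to $1$. All moments of its size are bounded, uniformly in $N$ and $r$.
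\item[(b)] For $i$ uniform in $B$, the law of $\xi^i$ converges to $\pi_r$. For $i$ uniform among all variables, $\P(i\in V_t^A)\to\eta^{|t|}p(t)$. Given $i\in V_t^A$, the law of $\xi^i$ converges to that of the root survey of $T$ given $T_R=t$.
\item[(c)] $\E\sum_\Gamma\Lambda X^\Gamma-(K-1)\alpha_B\,\E\Lambda\Xc=N\cP_r(\pi_r)+o(N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Explore the component of a variable. Any variable has on average $O(1)$ children, of which $O(\eta)$ lie in $A$. A variable of $B$ has on average $O(\eta)$ children in total. So the mean number of grandchildren is $O(\eta)$, with constants depending only on $K$ and $\alpha$. For small $\eta$, the exploration is therefore dominated by a subcritical two-type branching process whose offspring numbers have exponential moments. Part (a) follows.

The component converges in total variation to the following tree. Mark each variable of $T$ as belonging to $A$ with probability $\eta$, independently of everything else. Explore from the root, stopping at each clause whose variables are all unmarked, and regard these clauses as external. The rates agree, since $K\alpha_B/|B|\to\alpha K(1-\eta)^{K-1}$.

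In the decorated tree of Section~\ref{min_section}, the surveys just beyond these clauses are independent with law $\pi_r$, given the explored part. So the cavity recursion on the component reproduces the surveys of the decorated tree. Those surveys are independent of the marks, and (b) follows.

For (c), let $\Gamma$ be a tree. For a variable $i$, let $\Psi_i$ be $\Lambda\Xv$ computed from all the clauses at $i$ and the surveys directed toward $i$. Let $\Psi_{i\to a}$ be the same quantity with the clause $a$ omitted. For a clause $a\in\Phi_A$, let $\Psi_a$ be $\Lambda\Xc$ computed from the $K$ surveys directed toward $a$.

Lemma~\ref{cavity}(a) gives $\Psi_i=\Psi_{i\to a}+\Psi_a$. Root $\Gamma$ at a variable and sum out the spins from the leaves. The same lemma shows that $\Lambda X^\Gamma$ is the sum of $\Psi_i$ for the root and of $\Psi_{i\to a}$ for every other variable $i$, where $a$ is its parent. Each clause of $\Phi_A$ has $K-1$ children, so
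\[
\Lambda X^\Gamma=\sum_{i\in\Gamma}\Psi_i-(K-1)\sum_{a\in\Gamma\cap\Phi_A}\Psi_a .
\]
By the coupling above, in the limit a uniformly chosen variable has a Poisson$(\alpha K)$ number of clauses, with independent incoming surveys of law $\pi_r$. Likewise, a uniformly chosen clause of $\Phi_A$ has $K$ independent incoming surveys of law $\pi_r$. Part (a) gives uniform integrability and shows that components with cycles contribute $o(N)$. Hence
\[
\E\sum_\Gamma\Lambda X^\Gamma=N\,\E\Lambda\Xv-(K-1)(\alpha N-\alpha_B)\,\E\Lambda\Xc+o(N).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{local}}\label{local_proof}
Take $\eta=\eta_0$ and put $p_A=\eta^{|t|}p(t)$. Define
\[
S=\sum_{i\in V_t}\tau_i,\qquad S_A=\sum_{i\in V_t^A}\tau_i,\qquad Z(\mu)=\sum_\tau e^{-\beta H(\tau)+\mu S_A}.
\]

\medskip\noindent{\bf Step 1.} \emph{Bound the perturbed free energy.}

Apply Lemma~\ref{interp}, including the term $\mu S_A$ in $U$. Consider a tree component with $n\ge1$ elements of $V_t^A$. The field on it is the average of the $n$ functions $n\mu\tau_i$. We use convexity, then \eqref{one_site}, and then the first bound of Lemma~\ref{expansion}. The field increases $\Lambda X^\Gamma$ by at most
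\[
\frac1n\sum_i\Lambda(n\mu s^i)\le\mu\sum_i\E[s^i\mid\xi^i]+\frac{n^2\mu^2}2,
\]
where $s^i$ is the spin of $\xi^i$. Summing over components with the help of Lemma~\ref{forest}, we obtain
\begin{equation}\label{field_bound}
\limsup_{N\to\infty}\frac1N\E\log Z(\mu)\le F+\eps_r+\mu\,p_Am_r(t)+C\mu^2 .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{Show that $S_A$ concentrates.}

Let $m$ be any subsequential limit of $m_r(t)$. By \eqref{eps_r}, the right side of \eqref{field_bound} can be replaced by $F+\mu p_Am+C\mu^2$. By \eqref{bounded_dep}, Lemma~\ref{conc} applies to $\log Z(\mu)$. So for each $\mu\ne0$, w.o.p.
\[
Z(\mu)/Z(0)\le\exp\big(N(\mu p_Am+2C\mu^2)\big).
\]
Apply the exponential Markov inequality under $G_\beta$ with $\mu=\pm\eps/(4C)$. It shows that for each $\eps>0$, w.o.p. $|S_A/N-p_Am|\le\eps$. Only one number $m$ can have this property, and so $m_r(t)$ converges to $m$.

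\medskip\noindent{\bf Step 3.} \emph{Pass from $S_A$ to $S$.}

By symmetry, we may choose $A$ uniformly among sets of its size, independently of $(\Phi,\tau)$. Given $(\Phi,\tau)$, the mean of $S_A$ is $\eta^{|t|}S+O(1)$, and by \eqref{bounded_dep} its variance is $O(N)$. Here the constants depend on $t$. Chebyshev's inequality gives, for large $N$,
\[
\P\big(|S/N-p(t)m|>\eps\big)\le2\,\P\big(|S_A/N-p_Am|>\eta^{|t|}\eps/2\big).
\]
This proves the concentration in Theorem~\ref{local}. It also shows that the limit \eqref{m_def} exists and that
\begin{equation}\label{m_conv}
m_\beta(t)=\lim_{r\to\infty}m_r(t).
\end{equation}
The martingale property passes to the limit by bounded convergence. \qed

\section{Proof of Theorem~\ref{decorr}}\label{decorr_proof}
Fix $\eta\in(0,\eta_0]$, a set $A$ of size $\lfloor\eta N\rfloor$, and an integer $k\ge1$. A \emph{probe} is a set of $k+1$ clauses of $\Phi$ with the following form.
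\begin{itemize}
\item Some variable of $A$, the \emph{center}, occurs once in each of these clauses, always with the same sign, and occurs nowhere else.
\item Exactly one position in these clauses is filled by a variable of $B$, the \emph{site} of the probe.
\item Every other position is filled by a variable of $A$ that occurs nowhere else.
\end{itemize}
Distinct probes have no clauses or $A$-variables in common. Let $n$ be the number of probes. Let $i_1,\dots,i_n$ be their sites, and let $-\omega_1,\dots,-\omega_n$ be the signs with which the sites occur in them. Let $\Phi^0$ be the formula with all probe clauses deleted, and write $G^0_\beta,G^0_{\beta'}$ for its Gibbs measures.

Let $\cH$ be the $\sigma$-algebra generated by all of $\Phi$ except the pairs $(i_j,\omega_j)$. Probes can be recognized without looking at the labels or signs in positions filled from $B$. Therefore, given $\cH$, the pairs $(i_j,\omega_j)$ are independent and uniform on $B\times\{\pm1\}$.

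Adding a clause destroys at most $K$ probes and creates at most one. By local convergence and Lemma~\ref{conc}, $n/N$ is w.o.p.\ within any fixed distance of a constant $\rho$. The center has degree $k+1$, so
\begin{equation}\label{rho}
0<\rho\le\frac{(\alpha K)^{k+1}}{(k+1)!}.
\end{equation}

Now sum out the $A$-variables of the $j$th probe. The result is proportional to
\[
1+\lambda^k\Big(1-2^{2-K}b\,\frac{1-\omega_j\tau_{i_j}}2\Big).
\]
This equals a constant independent of $\omega_j$ times $e^{h\omega_j\tau_{i_j}}$, where
\[
h=-\frac12\log\Big(1-\frac{2^{2-K}b\,\lambda^k}{1+\lambda^k}\Big).
\]
Consequently, as far as the coordinates in $B$ are concerned,
\begin{equation}\label{tilted}
G_\beta(\tau)\propto G_\beta^0(\tau)\,e^{h\sum_j\omega_j\tau_{i_j}},\qquad
G_{\beta'}(\sigma)\propto G_{\beta'}^0(\sigma)\,e^{h'\sum_j\omega_j\sigma_{i_j}},
\end{equation}
where $h'$ is defined like $h$ with $\beta'$ in place of $\beta$. The case $\beta'=\infty$ follows by taking the limit. As $k\to\infty$ we have $h\sim2^{1-K}b\lambda^k$, and $\lambda$ is strictly decreasing in $\beta$. Together with \eqref{rho}, this gives
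\begin{equation}\label{small}
h\to0,\qquad h'/h\to0,\qquad \rho/h\to0,\qquad k\rho\to0\qquad\text{as }k\to\infty.
\end{equation}

The next proposition limits how well $\tau$ can be predicted without seeing the probes. It is essential that $c_0$ does not depend on $k$.

\begin{prop}\label{predict}
For every $\delta\in(0,1)$ there is $c_0>0$ such that the following holds for all large $k$. There is an event $\cE$, determined by $\Phi$ and holding w.o.p., such that for every $\cH$-measurable $w\in[-2,2]^B$,
\[
\P\bigg(\cE\cap\Big\{\frac1{|B|}\sum_{i\in B}\Big(w_i\tau_i-\frac{w_i^2}2\Big)\ge\frac{q_*}2+\delta\Big\}\ \bigg|\ \cH\bigg)\le3e^{-c_0h^2n}.
\]
\end{prop}

We first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{decorr}]
Let $\eps\in(0,1)$. Let $\delta_0$ be a sufficiently small absolute constant times $\eps^2$, and put $\eta=\min(\eta_0,\delta_0)$. Take any $R$ large enough that $\E\,m_\beta(T_R)^2\ge q_*-\delta_0$. Choose a finite set $\cS$ of trees with $\P(T_R\notin\cS)\le\delta_0$.

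Put $m_i=m_\beta(T_R(i))$ if $T_R(i)\in\cS$, and $m_i=0$ otherwise. Define $m_i^0$ in the same way from $\Phi^0$, so that $m^0$ is $\cH$-measurable. By \eqref{bounded_dep}, the vectors $m$ and $m^0$ differ in at most $C(\cS)(k+1)n$ coordinates. By \eqref{small}, for large $k$ this number is w.o.p.\ at most $\delta_0N$.

Write $(v,v')=|B|^{-1}\sum_{i\in B}v_iv_i'$. By Theorem~\ref{local} and the concentration of $|V_t|$, w.o.p.\ both $(m^0,\tau)$ and $(m^0,m^0)$ differ from $q_*$ by at most an absolute constant times $\delta_0$. So the event
\[
\cE'=\Big\{(m^0,\tau)-\tfrac12(m^0,m^0)\ge\tfrac12q_*-\tfrac14\eps^2\Big\}
\]
holds w.o.p. For $v\in\{\pm1\}^B$ and $w=m^0+\eps v$, we have
\[
(w,\tau)-\tfrac12(w,w)=(m^0,\tau)-\tfrac12(m^0,m^0)+\eps\,(v,\tau-m^0)-\tfrac12\eps^2.
\]
On $\cE'\cap\{(v,\tau-m^0)\ge\eps\}$, this is at least $q_*/2+\eps^2/4$. Apply Proposition~\ref{predict} with $\delta=\eps^2/4$, to both $v$ and $-v$. We obtain, for every fixed $v$,
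\begin{equation}\label{fixed_v}
\P\big(\cE\cap\cE'\cap\{|(v,\tau-m^0)|\ge\eps\}\,\big|\,\cH\big)\le6e^{-c_0h^2n}.
\end{equation}

We now replace $v$ by $\sigma$. Let $\bar\sigma$ be the mean of $G^0_{\beta'}$. By \eqref{tilted} and Jensen's inequality, the density of the $B$-marginal of $G_{\beta'}$ with respect to that of $G_{\beta'}^0$ satisfies
\[
D(v)\le\exp\Big(h'\sum_j\omega_j(v_{i_j}-\bar\sigma_{i_j})\Big),\qquad\text{and so}\quad \E[D(v)^2\mid\cH]\le e^{8h'^2n}.
\]
The measure $G^0_{\beta'}$ is $\cH$-measurable, and $\sigma,\tau$ are independent given $\Phi$. Apply Cauchy--Schwarz and \eqref{fixed_v} for each $v$, and then average over $v$ under $G^0_{\beta'}$. This gives
\[
\P\big(\cE\cap\cE'\cap\{|(\sigma,\tau-m^0)|\ge\eps\}\,\big|\,\cH\big)\le\sqrt6\,\exp\big(4h'^2n-\tfrac12c_0h^2n\big).
\]
By \eqref{small}, we can fix $k$ so large that $16h'^2\le c_0h^2$. Since $n\ge\rho N/2$ w.o.p., we conclude that w.o.p. $|(\sigma,\tau-m^0)|<\eps$.

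Finally, restore the coordinates in $A$ and replace $m_i^0$ by $m_\beta(T_R(i))$. This changes the average by at most an absolute constant times $\delta_0$, w.o.p. The theorem follows, with $2\eps$ in place of $\eps$.
\end{proof}

Proposition~\ref{predict} rests on two further results. Write $\E_\omega$ for the average over the probe signs alone, and for $x\in(0,1)$ define
\[
W_x=\frac1x\log\E_\omega Z_\beta^x .
\]
Recall $q_r$ from \eqref{mq_def}.

\begin{prop}\label{moment}
For all $k$, all $r$, and all $x=L/r$ with $0<L<r$,
\[
\limsup_{N\to\infty}\frac{\E W_x}N\le F+\eps_r+\rho h^2\Big(\frac x2\,q_r(x)+Ch+\frac{C\rho}h\Big).
\]
\end{prop}

\begin{prop}\label{endogeny}
For every $\delta>0$ there is a rational $x\in(0,1)$ such that
\[
\limsup_{r\to\infty,\ rx\in\mathbb N}q_r(x)\le q_*+\delta.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{predict}}
By Proposition~\ref{endogeny}, choose $x$ with $\limsup_rq_r(x)\le q_*+\delta/4$. This choice does not involve $k$. Let $r\to\infty$ in Proposition~\ref{moment}, and then use \eqref{small}. For all large $k$, we get
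\[
\limsup_{N\to\infty}\frac{\E W_x}N\le F+x\rho h^2\Big(\frac{q_*}2+\frac\delta6\Big).
\]
Lemma~\ref{conc} applies to $W_x$. Indeed, an added clause creates or destroys at most $K+1$ probes, and fixing the sign of one probe instead of averaging over it changes $W_x$ by at most $2h$. Since $\log Z_\beta$ and $n$ also concentrate, the event
\[
\cE=\Big\{W_x\le\log Z_\beta+xh^2n\Big(\frac{q_*}2+\frac\delta4\Big)\Big\}
\]
holds w.o.p. From now on we condition on $\cH$ and assume $n\ge1$. Put $\ell_i(\tau)=w_i\tau_i-w_i^2/2$, so that $|\ell_i|\le4$.

\medskip\noindent{\bf Step 1.} \emph{Reduce to an average over the sites.}

If $\tau$ is drawn from $G_\beta^0$, it is independent of the sites. Hoeffding's inequality then shows that the average of $\ell_{i_j}(\tau)$ over $j$ falls more than $\delta/4$ below the average of $\ell_i(\tau)$ over $B$ with probability at most $e^{-\delta^2n/512}$. By \eqref{tilted}, passing to $G_\beta$ multiplies this probability by at most $e^{2hn}$. For large $k$, the product is at most $e^{-h^2n}$. So it remains to bound $\E[\mathbf 1_\cE\,G_\beta(S)\mid\cH]$, where
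\[
S=\bigg\{\tau:\frac1n\sum_j\ell_{i_j}(\tau)\ge\frac{q_*}2+\frac{3\delta}4\bigg\}.
\]
Condition on the sites as well. Then $S$ is a fixed set, which we may assume is nonempty.

\medskip\noindent{\bf Step 2.} \emph{Bias the signs in the direction of $w$.}

Let $f(\omega)$ be the logarithm of the partition function restricted to $S$. By \eqref{tilted}, $f$ extends smoothly to $[-1,1]^n$. We have $0\le\partial_j^2f\le h^2$, and $\partial_jf=h\langle\tau_{i_j}\rangle_S$, where $\langle\cdot\rangle_S$ is the Gibbs average conditioned on $S$. So the discrete derivative $\frac12(f|_{\omega_j=1}-f|_{\omega_j=-1})$ is within $h^2$ of $h\langle\tau_{i_j}\rangle_S$.

For $z\in[0,1]$, let $\E^z$ make the signs independent with means $z\,xh\,w_{i_j}$. By the definition of $S$,
\begin{align*}
\frac{d}{dz}\E^zf&\ge xh^2\,\E^z\Big\langle\sum_jw_{i_j}\tau_{i_j}\Big\rangle_S-2xh^3n\\
&\ge xh^2\Big[n\Big(\frac{q_*}2+\frac{3\delta}4-2h\Big)+\frac12\sum_jw_{i_j}^2\Big].
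\end{align*}
A sign with mean $y$ has relative entropy at most $y^2/2+y^4$ with respect to a uniform sign. So the relative entropy of $\E^1$ with respect to $\E^0=\E_\omega$ is at most $\frac12x^2h^2\sum_jw_{i_j}^2+16x^4h^4n$. The Gibbs variational principle now gives, for large $k$,
\[
W_x\ge\frac1x\log\E_\omega e^{xf}\ge\E_\omega f+xh^2n\Big(\frac{q_*}2+\frac{5\delta}8\Big).
\]

\medskip\noindent{\bf Step 3.} \emph{Compare the two bounds on $W_x$.}

On $\cE$, we have shown that $\log Z_\beta\ge\E_\omega f+\frac38\delta xh^2n$. Flipping one sign changes $f$ by at most $2h$. By the bounded differences inequality, $f\le\E_\omega f+\frac18\delta xh^2n$ except with probability $\exp(-\delta^2x^2h^2n/128)$. When this holds and $\cE$ occurs,
\[
G_\beta(S)=e^f/Z_\beta\le\exp\big(-\tfrac14\delta xh^2n\big).
\]
Adding the three error terms proves the proposition with $c_0=\delta^2x^2/128$. \qed

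\subsection{Proof of Proposition~\ref{moment}}
Condition on all of $\Phi_A$ except the probe signs $\omega$. Apply Lemma~\ref{interp} with $\pi=\pi_r$, and with $e^U$ equal to the product of the clause weights of $\Phi_A$. Then average over the conditioning.

Suppose that on the right side $\omega$ were fixed at level $0$, instead of being sampled at level $L$. By Lemma~\ref{forest}(c), the bound would be $N(F+\eps_r)+o(N)$. So we only need to estimate the difference between these two versions. By additivity of $\Lambda$, it is a sum over components.

Call a component with its probes deleted \emph{bare}. Given the bare components and $n$, the sites are independent and uniform in $B$. A bare component that receives $n'$ probes contributes at most $2hn'$ to the difference. By Lemma~\ref{forest}(a) and the concentration of $n$, the expected number of probes that share a bare component with another probe is at most $C\rho^2N+o(N)$. The expected number on components with cycles is $o(N)$. Together, these two kinds of probes contribute at most $Ch\rho^2N+o(N)$.

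Now consider a bare tree that receives exactly one probe, at the site $i$. Let $\xi$ be the survey of $i$ in the bare tree. By \eqref{one_site}, we must compare two versions of $\Lambda(h\omega s)$, where $\omega$ is now a single sign and $s$ is the spin of $\xi$. Put
\[
q_l(\xi)=\E\big[\E[s\mid\xi_l]^2\,\big|\,\xi_0=\xi\big]\in[0,1],
\]
which is nondecreasing in $l$. We apply Lemma~\ref{expansion} with parameters bounded by $1$. If $\omega$ is fixed at level $0$ and then averaged, the result is
\[
\frac{h^2}2\sum_{l=1}^rx_l(q_l-q_{l-1})+O(h^3).
\]
If $\omega$ is sampled at level $L$, the conditional mean of $h\omega s$ vanishes before level $L$, and the result is
\[
\frac{h^2}2\Big[x\,q_L+\sum_{l>L}x_l(q_l-q_{l-1})\Big]+O(h^3).
\]
The difference is at most $\frac12h^2x\,q_L(\xi)+Ch^3$.

Finally, for $i$ uniform in $B$, the survey of $i$ in its bare component equals $\xi^i$ unless that component receives a probe. This has probability at most $C\rho+o(1)$. By Lemma~\ref{forest}(b), the mean of $q_L(\xi)$ is therefore at most $q_r(x)+C\rho+o(1)$. Summing over the probes, whose number is concentrated at $\rho N$, gives the stated bound. \qed

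\subsection{Proof of Proposition~\ref{endogeny}}
Fix $r$, an even integer $L\ge2$ with $y:=L/r\le1/2$, and a depth $R\ge2$. Equip each input of $\Xv$ and $\Xc$ with an independent copy of the decorated tree from Section~\ref{min_section}, and use the root survey as the survey of that input. Let $\cG$ be generated by $d$, the signs, and the depth-$R$ trees of all the inputs. For $l\le L$, define
\[
\cV_l(X)=\E\Var(X_l\mid\cG),\qquad \cB_{l,R}=\cV_l(\Xv)-\alpha(K-1)\cV_l(\Xc).
\]
No constant below depends on $r$, $L$, $l$ or $R$.

\medskip\noindent{\bf Step 1.} \emph{Use near-optimality to bound $\cB_{l,R}$ from below on average.}

Consider the new levels $y<x_{L+1}<\dots<x_r$. As the new survey, take the conditional law of $\xi_L$ given $T_R$. This is a random element of $\cM_{r-L+1}$, whose law we call $\pi'$. Let $X$ be $\Xv$ or $\Xc$. For the new order parameter, the recursion \eqref{recursion} yields
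\[
\Lambda'X=\frac1y\log\E\big[e^{yX_L}\,\big|\,\cG\big].
\]
Put $\tilde\cV_l=\E\Var(\E_lX_L\mid\cG)$. We apply Lemma~\ref{expansion} to both order parameters, using that $d$ has all moments:
\begin{align*}
\E\Lambda'X&=\E X_L+\frac y2\,\tilde\cV_L+O(y^2),\\
\E\Lambda X&=\E X_L+\frac12\sum_{l=1}^L\frac lr\,(\tilde\cV_l-\tilde\cV_{l-1})+O(y^2).
\end{align*}
The first bound of that lemma also gives $\tilde\cV_l=\cV_l(X)+O(y)$. Summation by parts shows that
\[
\E\Lambda'X-\E\Lambda X=\frac1{2r}\sum_{l=0}^{L-1}\cV_l(X)+O(y^2).
\]
By \eqref{upper_all}, the functional at $\pi'$ is at least $F=\cP_r(\pi_r)-\eps_r$. Therefore
\begin{equation}\label{B_lower}
\frac1L\sum_{l=0}^{L-1}\cB_{l,R}\ge-Cy-\frac{2\eps_r}y .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{Bound $\cB_{l,R}$ from above by a Hoeffding decomposition.}

Let $f=\Xv_l$ with $l<L$. For each clause $a\le d$, let $\Xi_a$ collect the level-$l$ states of its $K-1$ inputs. Given $\cG$, these groups are independent. Let $f=\sum_{U\subset\{1,\dots,d\}}f_U$ be the corresponding Hoeffding decomposition, and define
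\[
\cC_{l,R}=\E\sum_{|U|\ge3}\Big(\frac{|U|}2-1\Big)f_U^2\ \ge0.
\]
Comparing the coefficients of each $f_U^2$, we have
\begin{equation}\label{hoeffding}
\cV_l(\Xv)=\frac12\,\E\sum_U|U|f_U^2+\frac12\,\E\sum_{|U|=1}f_U^2-\cC_{l,R}.
\end{equation}
We will express the first two terms through the clause function $g=\Xc_l$.

The function $g$ depends on the signs $J$ and on the level-$l$ states $\zeta_1,\dots,\zeta_K$ of its inputs. Let $T^1,\dots,T^K$ be the trees of these inputs. Let $\Pi$ be the operation of subtracting the conditional mean over $\zeta_2,\dots,\zeta_K$ given $T_R^2,\dots,T_R^K$, with everything else held fixed. Set
\[
g^{(j)}=\E\big[g\mid J,T^1_j,\zeta_2,\dots,\zeta_K\big],\qquad I=\E(\Pi g)^2,\qquad I_j=\E(\Pi g^{(j)})^2 .
\]

The first sum in \eqref{hoeffding} has the same mean as the sum over $a$ of the conditional variance of $f$ in $\Xi_a$. The second has the same mean as the sum over $a$ of the conditional variance of $\E[f\mid\cG,\Xi_a]$. By size-biasing $d$, each mean is $\alpha K$ times the corresponding quantity for one extra clause, added to a Poisson$(\alpha K)$ number of others.

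By Lemma~\ref{cavity}(a), $f$ is then the sum of two terms. One does not involve the extra clause, and so it drops out of both variances. The other is $g$, with $\zeta_1$ replaced by the output $\hat\xi_l$ of the other clauses. Those clauses and the depth-$R$ trees of their inputs form a tree $\hat T$ of depth $R+1$. Hence the two means are $\alpha KI$ and $\alpha KI_{R+1}$, except that they are computed with $(\hat T,\hat\xi_l)$ in place of $(T^1_{R+1},\zeta_1)$.

By Lemma~\ref{cavity}(b) and the construction of the decorated tree, these two pairs have the same law after reweighting by $D_l$. The reweighting preserves the law of $\hat T$, and $\E|D_l-1|\le Cy$. Since $|g|\le\beta$, the replacement changes $I$ and $I_{R+1}$ by $O(y)$.

Next, $g^{(j)}$ and $\Pi g^{(j)}$ are martingales in $j$, and $\Pi$ is a contraction in $L^2$. Thus
\begin{equation}\label{e_sum}
I_{R+1}-I_R\le e_{l,R}:=\E\big(g^{(R+1)}-g^{(R)}\big)^2,\qquad\text{and}\qquad\sum_Re_{l,R}\le\beta^2 .
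\end{equation}
The last bound holds because $g^{(j)}$ does not depend on the depth to which $T^2,\dots,T^K$ are revealed. So far we have shown that
\[
\cV_l(\Xv)\le\frac{\alpha K}2\,(I+I_R+e_{l,R})-\cC_{l,R}+Cy .
\]

Now decompose $g$ with respect to its $K$ inputs, given $J$ and the depth-$R$ trees. By symmetry, the mean square of the component indexed by a set of size $j$ is a number $c_j$ depending only on $j$. Then
\[
\cV_l(\Xc)=\sum_{j\ge1}\binom Kjc_j,\qquad I=\cV_l(\Xc)-c_1,\qquad I_R=\sum_{j\ge1}\binom{K-1}jc_j .
\]
Since $K\binom{K-1}j=(K-j)\binom Kj$, we get
\[
\frac K2(I+I_R)-(K-1)\cV_l(\Xc)=\sum_{j\ge2}\binom Kj\Big(1-\frac j2\Big)c_j\le0 .
\]
We conclude that
\begin{equation}\label{B_upper}
\cB_{l,R}\le-\cC_{l,R}+Cy+Ce_{l,R}.
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Show that $\cC_{l,R}$ detects randomness not explained by the tree.}

Define
\[
\Delta_{l,R}=\E\Var\big(\E[s\mid\xi_l]\,\big|\,T_R\big)=q_r(l/r)-\E\,m_r(T_R)^2 .
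\]
We claim that for every $\delta>0$ there is $\delta'>0$, independent of $r,l,R$, such that
\begin{equation}\label{detect}
\Delta_{l,R}\ge\delta\quad\Longrightarrow\quad\cC_{l,R}\ge\delta'.
\end{equation}

For an integer $j\ge1$, let $\mathcal A_j$ be the event that all of the following hold.
\begin{itemize}
\item We have $d=4$, and the summed spin has sign $+1$ in all four clauses.
\item The inputs of clause $4$ have no children.
\item In each clause $a\in\{1,2,3\}$, the input in position $3$ has exactly $j$ child clauses. It occurs in each of them with the same sign as in $a$, and their other variables have no children.
\item In each clause $a\in\{1,2,3\}$, the inputs in positions $4,\dots,K$ have no children.
\end{itemize}
The three inputs in position $2$ of clauses $1,2,3$ are unrestricted. Since $R\ge2$, we have $\mathcal A_j\in\cG$. Its probability is positive and does not depend on $r,l,R$.

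An input with a finite tree has a chain that is deterministic until the last level, where the spin is drawn from the Gibbs marginal of that tree. So on $\mathcal A_j$,
\[
\Xv_{r-1}=\text{const}+\log\Big(1-\varpi+\varpi\prod_{a=1}^3(1-\kappa z_a)\Big),
\]
where
\[
\varpi=\frac\lambda{1+\lambda}\in\Big(0,\frac12\Big),\qquad\kappa=\frac{2^{3-K}b\,\lambda^j}{1+\lambda^j},\qquad z_a=\E_{r-1}\frac{1+J_{a,2}s_{a,2}}2 .
\]
Apply \eqref{rpc} to the levels above $l$, and expand the logarithm:
\[
f=\text{const}-\sum_{n\ge1}\frac{\varpi^n}n\,\E_l\prod_{i=1}^n\Big(1-\prod_{a=1}^3\big(1-\kappa z_a^{\gamma^i}\big)\Big).
\]
Here the leaves $\gamma^i$ are sampled from the cascade weights, and $\E_l$ also averages over the cascade and these leaves.

Expand further in powers of $\kappa$. For small $\kappa$, the terms of order at least four sum to $O(\kappa^4)$, uniformly in all the other parameters. A term that omits one of the three inputs contributes nothing to $f_{\{1,2,3\}}$. Each remaining term contains each input exactly once. By independence, its expectation is a multiple of $\bar z_1\bar z_2\bar z_3$, where $\bar z_a=\E_lz_a$. The total coefficient is therefore the same as for deterministic $z_a$, namely
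\[
(-\varpi+3\varpi^2-2\varpi^3)\kappa^3=-\varpi(1-\varpi)(1-2\varpi)\kappa^3.
\]
So on $\mathcal A_j$,
\[
f_{\{1,2,3\}}=-\varpi(1-\varpi)(1-2\varpi)\,\kappa^3\prod_{a=1}^3\big(\bar z_a-\E[\bar z_a\mid\cG]\big)+O(\kappa^4).
\]
Given $\mathcal A_j$, the three factors are independent, and each has mean square $\Delta_{l,R}/4$. If $\Delta_{l,R}\ge\delta$, it follows that
\[
\E\big[f_{\{1,2,3\}}^2\,\big|\,\mathcal A_j\big]^{1/2}\ge\varpi(1-\varpi)(1-2\varpi)(\delta/4)^{3/2}\kappa^3-C\kappa^4 .
\]
Choose $j$, depending on $\delta$, so large that the right side is positive. Since
\[
\cC_{l,R}\ge\tfrac12\,\P(\mathcal A_j)\,\E\big[f_{\{1,2,3\}}^2\,\big|\,\mathcal A_j\big],
\]
this proves \eqref{detect}.

\medskip\noindent{\bf Step 4.} \emph{Choose the level and the depth.}

Average \eqref{B_upper} over $0\le l<L$ and $2\le R\le R_1+1$, and use \eqref{B_lower} and \eqref{e_sum}. Each $\cC_{l,R}$ is nonnegative, and half of the values of $l$ are at least $L/2$. So there are $l\ge L/2$ and $R\le R_1+1$ with
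\[
\cC_{l,R}\le C\Big(y+\frac1{R_1}+\frac{\eps_r}y\Big).
\]
Given $\delta$, take $\delta'$ from \eqref{detect}. Fix a rational $y\le1/2$ and an integer $R_1$ such that $C(y+1/R_1)<\delta'/2$, and put $x=y/2$. For large $r$ with $rx\in\mathbb N$, take $L=2rx$. Then $\cC_{l,R}<\delta'$ by \eqref{eps_r}, and hence $\Delta_{l,R}<\delta$. Monotonicity in the level and in the depth gives
\[
q_r(x)\le q_r(l/r)\le\E\,m_r(T_R)^2+\delta\le\E\,m_r(T_{R_1+1})^2+\delta .
\]
By \eqref{m_conv}, the right side converges to $\E\,m_\beta(T_{R_1+1})^2+\delta$, which is at most $q_*+\delta$. \qed

\section{Proof of Theorem~\ref{main}}\label{main_proof}
Let $\eps>0$, and let $u$ be as in \eqref{u_def}. Choose $R$ large enough that Theorem~\ref{decorr} applies and that
\[
\big|\E[m_\beta(T_R)m_{\beta'}(T_R)]-u\big|\le\eps .
\]
Choose a finite set $\cS$ of trees with $\P(T_R\notin\cS)\le\eps$. By the concentration of $|V_t|$, w.o.p.\ at most $2\eps N$ variables lie outside $\bigcup_{t\in\cS}V_t$. So Theorem~\ref{decorr} shows that w.o.p.
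\[
\bigg|\cR(\sigma,\tau)-\sum_{t\in\cS}m_\beta(t)\,\frac1N\sum_{i\in V_t}\sigma_i\bigg|\le3\eps .
\]
Since $\beta'<\infty$, Theorem~\ref{local} applies to $\sigma$. It shows that w.o.p.\ the sum over $\cS$ is within $\eps$ of $\sum_{t\in\cS}p(t)m_\beta(t)m_{\beta'}(t)$. This last quantity is within $2\eps$ of $u$. Therefore $|\cR(\sigma,\tau)-u|\le6\eps$ w.o.p., and $\eps$ was arbitrary. \qed

\end{document}
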